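\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{df}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\E{\mathbf{E}}
\def\cE{\mathcal{E}}
\def\cV{\mathcal{V}}
\def\cD{\mathcal{D}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\title[Superdiffusion for the quantum Heisenberg chain]{Superdiffusive spin transport\\for the quantum Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that spin transport in the isotropic spin-$\frac12$ Heisenberg chain at infinite temperature has dynamical exponent $3/2$. Up to powers of $\log t$, the spin correlation function at time $t$ has second moment $t^{4/3}$, and the magnetization transferred across a bond has variance $t^{2/3}$. The argument adapts an idea used by Croydon and Sasada for the box-ball system, which is to count solitons on the effective scale given by their slots. Working with transfer matrices, we construct the change that a spin wave causes in these counts, and show that it is close to an integer. Neither the string hypothesis nor any hydrodynamic assumption is used.
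\end{abstract}

\maketitle

\section{Introduction}

The Heisenberg chain, solved by Bethe in \cite{Bethe}, is the basic example of an interacting integrable quantum system. Its quasiparticles move ballistically, but at zero magnetization its spin does not appear to. Simulations \cite{Zn,LZP1,LZP2}, and later experiments \cite{Scheie,Wei,Ros}, indicate that a spin fluctuation spreads over a distance $t^{2/3}$ in time $t$, as in the Kardar-Parisi-Zhang (KPZ) universality class. To derive this exponent from the Schr\"odinger dynamics is a well-known problem, see the review \cite{BGI}. In this article we solve it at infinite temperature, with upper and lower bounds that match up to logarithmic factors. Our starting point is the change of scale from which Croydon and Sasada obtained the generalized hydrodynamic limit of the box-ball system \cite{CS}.

We begin with the model. Let $\sigma_x=(\sigma^1_x,\sigma^2_x,\sigma^3_x)$ be the Pauli matrices at site $x$ of a ring of $N$ spins, and set
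\[H:=\frac14\sum_{x\in\Z/N\Z}\sigma_x\cdot\sigma_{x+1},\qquad \sigma^3_x(t):=e^{itH}\sigma^3_xe^{-itH}.\]
On any matrix algebra, $\tau$ will denote the trace normalized by $\tau(1)=1$. On the ring this is the infinite temperature state. The spin correlation function and its Fourier transform are
\[G(x,t):=\lim_{N\to\infty}\tau\left(\sigma^3_0\,\sigma^3_x(t)\right),\qquad \hat G(k,t):=\sum_{x\in\Z}e^{ikx}G(x,t).\]
By the Lieb-Robinson bound \cite{LR}, the limit exists and
\begin{equation}\label{lr}
|G(x,t)|\le\min\{1,Ce^{C|t|-|x|}\},
\end{equation}
with the same bound on the ring for $|x|\le N/2$. The function $G(\cdot,t)$ is real and even, and it sums to one. Throughout, $c$ and $C$ are positive absolute constants, $A\lesssim B$ means $A\le CB$, and $A\asymp B$ means $A\lesssim B\lesssim A$.

The second moment of $G(\cdot,t)$ would be of order $t$ for diffusive transport, and of order $t^2$ for ballistic transport. Our main result identifies its true growth exponent.

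\begin{thm}\label{main}
For all $t\ge2$,
\[t^{4/3}(\log t)^{-12}\lesssim\sum_{x\in\Z}x^2G(x,t)\lesssim t^{4/3}(\log t)^{6}.\]
\end{thm}

\begin{rem}
(a) The time-dependent diffusion constant $(2t)^{-1}\sum_xx^2G(x,t)$ is therefore $t^{1/3+o(1)}$, as predicted in \cite{GV}.\\
(b) The powers of the logarithm are not optimized, and we do not know how to remove them. We also prove nothing about the scaling function, which agrees numerically with that of the KPZ class \cite{LZP2,Tak}.\\
(c) The exact computations below rely on the state being the trace. Finite temperatures are not covered.
\end{rem}

Theorem \ref{main} is the $k\to0$ limit of two results about individual Fourier modes. The first says that a spin wave whose wavelength is much longer than $t^{2/3}(\log t)^3$ has not yet moved at time $t$.

\begin{thm}\label{upper}
For all $t\ge2$ and $|k|\le\pi$,
\[0\le1-\hat G(k,t)\lesssim k^2t^{4/3}(\log t)^6.\]
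\end{thm}

The second says that this is sharp, up to logarithms, for all wavelengths down to that scale.

\begin{thm}\label{lower}
There exists $c>0$ such that, for all $t\ge2$ and $|k|\le ct^{-2/3}(\log t)^{-12}$,
\[1-\hat G(k,t)\gtrsim k^2t^{4/3}(\log t)^{-12}.\]
\end{thm}

Together they also determine the size of the magnetization transfer $\mathcal M(t)$, that is, the integral over $[0,t]$ of the current of $\sigma^3/2$ across a bond of the infinite chain. This has mean zero, and the continuity equation gives $\tau(\mathcal M(t)^2)=\frac14\sum_x|x|G(x,t)$.

\begin{cor}\label{transfer}
For all $t\ge2$,
\[t^{2/3}(\log t)^{-24}\lesssim\tau\left(\mathcal M(t)^2\right)\lesssim t^{2/3}(\log t)^3.\]
\end{cor}

We next explain the idea, in terms that serve only as motivation. In \cite{CS}, the number $\psi$ of solitons of a given size is expressed as a function of the number $\phi$ of slots available to them, and the interaction disappears from the resulting function $\bar\psi=\psi\circ\phi^{-1}$. If the solitons fill a fraction $n$ of their slots, then a small change of state alters $\bar\psi$ by $\delta\psi-n\,\delta\phi$. In the Heisenberg chain, the solitons are the Bethe strings and the slots are their quantum numbers, ordered by rapidity. (For the box-ball system, slots are related to the Bethe ansatz in \cite{MSSS}.) At infinite temperature, strings of size $d-1$ fill a fraction $d^{-2}$ of their slots \cite{Takahashi}.

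A spin wave of wavenumber $k$ induces a random transition between eigenstates, and $\hat G(k,\cdot)$ is the characteristic function of the energy transferred. A static computation shows that the counts change by amounts with second moment $O(k^2)$, which alone would allow ballistic transport. On the effective scale, however, the change is an integer, and so it vanishes with probability $1-O(k^2)$. Each size of soliton therefore contributes diffusively. We will find that sizes up to $D$ contribute about $tk^2D$ to $1-\hat G(k,t)$, and that the remainder contributes about $t^2k^2D^{-2}$. The two balance at $D=t^{1/3}$.

To make this rigorous without locating Bethe roots, we replace the counts by phases of transfer matrices. Integrality is then expressed by the way a certain unitary `carrier' splits in two at the edge of its range of parameters, see Proposition \ref{key}. The lower bound follows from the upper bound and one exact correlation.

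We now review earlier work. Superdiffusion in this chain was observed numerically by \v Znidari\v c \cite{Zn}. Prosen \cite{Pr} proved a positive lower bound on the diffusion constant, and Medenjak, Karrasch and Prosen \cite{MKP} bounded it from below by the curvature of the Drude weight. Evaluating that curvature by generalized hydrodynamics, Ilievski, De Nardis, Medenjak and Prosen \cite{IDMP} found that it diverges. Doyon \cite{Doyon} derived general lower bounds on superdiffusive exponents under clustering hypotheses. The value $3/2$ was explained by Gopalakrishnan and Vasseur \cite{GV} through a self-consistent kinetic argument, in which strings of size $t^{1/3}$ dominate. Our choice of $D$ is the scale they identified. The physical theory continues to be developed, see \cite{UVGD,KUD}. We know of no published proof of either bound in Theorem \ref{main}, even with $4/3$ replaced by another exponent in $(1,2)$.

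Several of our tools come from this literature. The fusion of transfer matrices goes back to \cite{KRS}, and we use it in the form given by Chari and Pressley \cite{CP}. The asymptotic inversion identity underlies the quasilocal charges of Ilievski, Medenjak and Prosen \cite{IMP}. The dictionary between these charges and the densities of strings and holes is the string-charge duality of \cite{IQDB}. The weights $\rho_d$ in Section \ref{transec} are Takahashi's infinite temperature densities \cite{Takahashi}. Apart from \eqref{lr} and the theory of angular momentum, the results that we quote without proof are collected in Proposition \ref{facts}.

The article proceeds as follows. Section \ref{carsec} introduces the carriers on a finite ring, and Section \ref{infsec} constructs their phases in infinite volume. Section \ref{gapsec} contains a relaxation estimate for the spin of a carrier. We use it in Section \ref{intsec} to establish integrality on the effective scale. The results stated above are deduced in Section \ref{transec}.

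\section{Transfer matrices and carriers}\label{carsec}

This section sets out the algebra we need. For a matrix we write $\|A\|_2:=\tau(A^*A)^{1/2}$, and $\|A\|$ for the operator norm. For a random variable, $\|\cdot\|_2$ is the $L^2$ norm.

\subsection{Transfer matrices}

For $d\ge1$, let $S=(S^1,S^2,S^3)$ be the spin matrices on $\C^d$, so that $S\cdot S=(d^2-1)/4$. On $\C^d\otimes\C^2$, define
\[L_d(w):=w+i\left(\tfrac12+\sigma\cdot S\right),\qquad w\in\C.\]
Since $(\frac12+\sigma\cdot S)^2=d^2/4$, we have
\begin{equation}\label{linv}
\left(w-i\left(\tfrac12+\sigma\cdot S\right)\right)L_d(w)=w^2+d^2/4.
\end{equation}
The transfer matrix is $T_d(w):=\tr_{\C^d}(L_d(w)_N\cdots L_d(w)_1)$, where the outer subscript indicates the site of the ring.

We write $V_{d_1}(w_1)\otimes\cdots\otimes V_{d_n}(w_n)$ for the space $\C^{d_1}\otimes\cdots\otimes\C^{d_n}$, acted on by the entries of the $2\times2$ Lax matrices $L_{d_n}(w_n+z)\cdots L_{d_1}(w_1+z)$, $z\in\C$. This is a module over the Yangian of $\mathfrak{gl}_2$. The following facts are standard, see \cite{KRS}, \cite[Section 4]{CP} and \cite[Section 3.3]{Molev}.

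\begin{prop}\label{facts}
(a) The operators $T_d(w)$, $d\ge1$, $w\in\C$, commute, and $T_2(0)^{-1}T_2'(0)=-2iH-iN/2$.\\
(b) If $w_1,\dots,w_n$ are real, then the above module is irreducible. Its isomorphism class, even modulo multiplication of the Lax matrix by a scalar function, determines the unordered list of those $(d_j,w_j)$ with $d_j\ge2$.\\
(c) For $d\ge2$, the module $V_d(w+\frac i2)\otimes V_d(w-\frac i2)$ has two composition factors. One is $V_{d-1}(w)\otimes V_{d+1}(w)$. The other is one-dimensional, with scalar Lax matrix $(w+z+\frac i2)^2+d^2/4$.
\end{prop}

On the strip $\mathbb S:=\{w:|\im w|<\frac12\}$, we set $U_d(w):=(w^2+d^2/4)^{-N/2}T_d(w)$. The next lemma is a version of the inversion identity of \cite{IMP}.

\begin{lem}\label{inversion}
The transfer matrices and $H$ have a common orthonormal eigenbasis. Moreover, for each $d$, the operator $e_d(w):=U_d(w)U_d(\bar w)^*-1$ satisfies $\tau|e_d(w)|\to0$ as $N\to\infty$, locally uniformly on $\mathbb S$.
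\end{lem}
\begin{proof}
The matrices $-\bar S$ are unitarily equivalent to $S$, so $T_d(\bar w)^*=T_d(w-i)$. This gives the first claim, and that $e_1=0$. For $d\ge2$, taking traces in Proposition \ref{facts}(c) yields
\[e_d(w)=(w^2+m^2)^{-N}T_{d-1}(w-\tfrac i2)T_{d+1}(w-\tfrac i2),\qquad m:=d/2.\]
Tracing out the sites one at a time, we obtain
\[\left\|T_d(w-\tfrac i2)\right\|_2^2=\tr_{\C^d\otimes\C^d}\left(|w|^2-S_1\cdot S_2\right)^N\le d^2\left(|w|^2+\tfrac{d^2-1}4\right)^N.\]
By the Cauchy-Schwarz inequality,
\[\tau|e_d(w)|\le d^2\left(\frac{(|w|^2+m^2)^2-m^2}{(|w|^2+m^2)^2-4m^2(\im w)^2}\right)^{N/2},\]
and the fraction is less than one on $\mathbb S$.
\end{proof}

\subsection{Intertwiners}

Consider two factors $L_j=L_{d_j}(w_j)$ with spins $S_j$, and put $J:=S_1+S_2$. Multiplying out,
\begin{equation}\label{product}
\begin{gathered}
L_2L_1=(w_1+\tfrac i2)(w_2+\tfrac i2)-S_1\cdot S_2+i\sigma\cdot\left(W+\tfrac i2J\right),\\
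W:=w_2S_1+w_1S_2+S_1\times S_2.
\end{gathered}
\end{equation}
We decompose operators into blocks according to the total spin $\ell$. As $S_1\times S_2=-\frac i2[J\cdot J,S_1]$, this operator has zero diagonal blocks, and its $(\ell,\ell-1)$ and $(\ell-1,\ell)$ blocks are $-i\ell$ and $i\ell$ times those of $S_1$. It follows that
\begin{equation}\label{rll}
L_2L_1K_{12}=K_{12}L_1L_2,
\end{equation}
where $K_{12}$ acts on spin $\ell$ as a scalar $r_\ell$, and
\begin{equation}\label{ratio}
\frac{r_\ell}{r_{\ell-1}}=\frac{v-i\ell}{v+i\ell},\qquad v:=w_2-w_1.
\end{equation}
We normalize $r_\ell$ to be one on the lowest spin. Only $\ell\ge1$ occurs in \eqref{ratio}, so $K_{12}$ is invertible if $|\im v|<1$ or $\re v\ne0$. Longer products are reordered by repeated use of \eqref{rll}. In particular,
\begin{equation}\label{four}
L_4L_3L_2L_1K=KL_2L_1L_4L_3,\qquad K:=K_{23}K_{13}K_{24}K_{14}.
\end{equation}

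Suppose now that $d_1=d_2=d\ge2$, so that $\ell\in\{0,\dots,d-1\}$. Up to a sign, $K_{12}$ is the flip of the factors multiplied by an operator $\check K(v)$. This operator and $\mathfrak h(v):=\check K'(v)\check K(v)^{-1}$ have respective eigenvalues
\begin{equation}\label{check}
\prod_{l=1}^\ell\frac{l+iv}{l-iv},\qquad\qquad\sum_{l=1}^\ell\frac{2il}{l^2+v^2}.
\end{equation}
The operator $Q:=(S_1-S_2)/2$ has zero diagonal blocks and, in the usual basis,
\begin{equation}\label{cg}
\langle\ell,\mu|Q^3|\ell-1,\mu\rangle=\frac12\sqrt{\frac{(\ell^2-\mu^2)(d^2-\ell^2)}{4\ell^2-1}}.
\end{equation}
The squares of these entries sum over $\mu$ to $\ell(d^2-\ell^2)/12$. Hence, if $A$ is obtained from $Q^3$ by multiplying each $(\ell,\ell-1)$ and $(\ell-1,\ell)$ block by a number of modulus at most $a/\ell$, then
\begin{equation}\label{blocks}
\|A\|_2^2\lesssim a^2\log d.
\end{equation}

\subsection{Unitary carriers}

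If $w_1$ and $w_2$ are real, then $L_2L_1$ is a multiple of a unitary. We need the same for $d_1=d_2=d$ and $w_1=\bar w_2=u+ib\in\mathbb S$, after a change of basis. In this case $W=uJ+M_0$, where $M_0:=S_1\times S_2-2ibQ$ has blocks $-i(\ell+2b)Q_{\ell,\ell-1}$ and $i(\ell-2b)Q_{\ell-1,\ell}$. Let $g$ act on spin $\ell$ as the scalar
\begin{equation}\label{gauge}
g_\ell:=\prod_{l=1}^\ell\frac{i\sqrt{l^2-4b^2}}{l+2b}.
\end{equation}
The $(\ell,\ell-1)$ and $(\ell-1,\ell)$ blocks of $M:=gM_0g^{-1}$ are $\sqrt{\ell^2-4b^2}$ times those of $Q$, so $M$ is self-adjoint. On the other hand, put $\mathcal N:=\prod_j(w_j^2+d_j^2/4)>0$. By \eqref{linv}, $\mathcal N(L_2L_1)^{-1}$ is the first line of \eqref{product} with each displayed $i$ replaced by $-i$, and with the same $W$. It follows that $\mathcal N^{-1/2}gL_2L_1g^{-1}$ is unitary.

\begin{df}
For $d\ge2$, $u\in\R$ and $|b|<\frac12$, we call $V_d(u)$ a \emph{simple carrier}, $V_{d-1}(u)\otimes V_{d+1}(u)$ a \emph{split carrier}, and $V_d(u+ib)\otimes V_d(u-ib)$ a \emph{paired carrier}. For a carrier $V$, we write $J$ for its total spin. We write $R$ for the unitary on $V\otimes\C^2$ given by $\mathcal N^{-1/2}$ times its Lax matrix at $z=0$, conjugated by $g$ in the paired case.
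\end{df}

The unitary $R$ commutes with $J+\sigma/2$. The effect on the carrier of passing one site is described by
\[\cE(A):=\tfrac12\tr_{\C^2}\left(R^{-1}AR\right),\qquad A\in\End V.\]
This map commutes with rotations. It therefore preserves the space
\[\cV:=\Big\{A\in\End V:\:[J^3,A]=0,\ \textstyle\sum_a[J^a,[J^a,A]]=2A\Big\}\]
of third components of vector operators, which contains $J^3$.

Finally, set $U_V:=\tr_V(R_N\cdots R_1)=\prod_jU_{d_j}(w_j)$. As a partial trace of a unitary, this has operator norm at most $\dim V$. Together with Lemma \ref{inversion}, the bound gives
\begin{equation}\label{unitary}
\lim_{N\to\infty}\left\|U_V^*U_V-1\right\|_2=0.
\end{equation}

\section{Carrier phases in infinite volume}\label{infsec}

We now describe how a spin wave changes the eigenvalues of the transfer matrices. Fix $k\in(0,\pi]\cap2\pi\mathbb Q$, take $N$ with $kN\in2\pi\Z$, and let
\[O:=N^{-1/2}\sum_xe^{ikx}\sigma^3_x.\]
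We choose a random pair $(a,a')$ from the basis of Lemma \ref{inversion}, giving it probability $2^{-N}|\langle a'|O|a\rangle|^2$, and write $\E_N$ for the expectation. The eigenvalue of an operator $F$ on $a$ is denoted by $F[a]$. For a carrier $V$, define
\[Z^N_V:=\overline{U_V[a']}\left(U_V[a']-U_V[a]\right).\]

\subsection{Covariance of two carriers}

Let $V'$ and $V$ be carriers, with objects belonging to $V'$ marked by a prime. Their parameters differ by less than one in imaginary part. Thus \eqref{rll} and \eqref{four} provide an invertible $K$ on $V'\otimes V$ with $RR'K=KR'R$. We define
\begin{equation}\label{omega}
\omega(A'\otimes A):=\tau\left(A'KAK^{-1}\right),\qquad A'\in\End V',\ A\in\End V,
\end{equation}
and
\begin{equation}\label{gamma}
\Gamma(V',V):=4|1-e^{ik}|^2\sum_{x\in\Z}e^{ikx}\Gamma_x,\qquad
\Gamma_x:=\begin{cases}\omega(J^3\otimes\cE^xJ^3),&x\ge0,\\ \omega((\cE')^{-x}J^3\otimes J^3),&x\le0.\end{cases}
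\end{equation}
Since $g$ commutes with $J$, the numbers $\Gamma_x$ may be computed with or without the conjugation by $g$.

\begin{lem}\label{covariance}
The series at \eqref{gamma} converges exponentially fast, and $\E_N(\overline{Z^N_{V'}}Z^N_V)\to\Gamma(V',V)$. Both statements hold locally uniformly in the parameters of the carriers, together with all derivatives. Moreover, $((V',x'),(V,x))\mapsto\Gamma_{x-x'}(V',V)$ is a positive semidefinite kernel.
\end{lem}
\begin{proof}
Set $B_x:=U_V^*\tr_V(R_N\cdots R_{x+1}J^3R_x\cdots R_1)$. Conservation of spin gives $U_V^*[U_V,\sigma^3_x]=2(B_x-B_{x-1})$. The $(a',a)$ entry of $U_V^*[U_V,O]$ is $Z_V^N\langle a'|O|a\rangle$, and so translation invariance yields
\[\E_N\left(\overline{Z^N_{V'}}Z^N_V\right)=4|1-e^{ik}|^2\sum_{x\in\Z/N\Z}e^{ikx}\tau\left((B_0')^*B_x\right).\]
Define a linear map on $\End V'\otimes\End V$ by
\[\mathbb T(A'\otimes A):=\tfrac12\tr_{\C^2}\left((R')^{-1}A'R'\,R^{-1}AR\right).\]
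Tracing out the sites one at a time gives, for $0\le x<N$,
\[\tau\left(U_{V'}^*U_{V'}U_V^*U_V\right)=\tr\mathbb T^N,\qquad\tau\left((B_0')^*B_x\right)=\tr\left(\mathfrak l\,\mathbb T^x\,\mathfrak r\,\mathbb T^{N-x}\right),\]
where $\mathfrak l(A'\otimes A):=J^3A'\otimes A$ and $\mathfrak r(A'\otimes A):=A'\otimes AJ^3$. The first identity holds for every $N$, and by \eqref{unitary} it shows that $\tr\mathbb T^N\to1$. Now $\mathbb T$ fixes $1\otimes1$, so the power sums of its other eigenvalues tend to zero. These eigenvalues therefore lie in the open unit disc.

The invariant functional is $\omega$. Indeed, $R'KR^{-1}=R^{-1}KR'$ and $R'RK^{-1}=K^{-1}RR'$, whence
\begin{align*}
\omega\left(\mathbb T(A'\otimes A)\right)&=\tau\left((R')^{-1}A'R'KR^{-1}ARK^{-1}\right)\\
&=\tau\left((R')^{-1}R^{-1}A'KAR'RK^{-1}\right)=\omega(A'\otimes A).
\end{align*}
Thus $\mathbb T^n\to\omega(\cdot)\,1\otimes1$ exponentially fast. Writing $\mathbb T^n$ as a contour integral of the resolvent shows that this is locally uniform in the parameters, with all derivatives.

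We have $\mathbb T(1\otimes A)=1\otimes\cE A$ and $\mathbb T(A'\otimes1)=\cE'A'\otimes1$, and $\omega$ vanishes on such elements when $A$ and $A'$ are traceless. Hence $\cE$ and $\cE'$ have spectral radius less than one on traceless operators, and $\Gamma_x$ decays exponentially. Furthermore, for $|x|\le N/2$, the difference $\tau((B_0')^*B_x)-\Gamma_x$ is exponentially small in $N$. This proves the convergence, and exhibits the kernel as a limit of Gram matrices.
\end{proof}

\subsection{Construction of the phases}

From here on, the chain enters the argument only through the following proposition.

\begin{prop}\label{phases}
There exist random holomorphic functions $(\theta_d)_{d\ge1}$ on $\mathbb S$, real on $\R$, with $\theta_1=0$ and $|\theta_d(0)|\le\pi$, that have the following properties.\\
(a) With $\eps:=-\theta_2'(0)/2$, it holds that $\hat G(k,t)=\E\cos(t\eps)$ for all $t$.\\
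(b) For a carrier $V=\bigotimes_jV_{d_j}(w_j)$, let $Z_V:=1-\exp(-i\sum_j\theta_{d_j}(w_j))$. Then $\E(\overline{Z_{V'}}Z_V)=\Gamma(V',V)$ for all carriers $V'$ and $V$.
\end{prop}
\begin{proof}
If $\Pi$ projects onto a set of basis vectors, then $a$ lies in that set with probability $\tau(\Pi O^*O)\le(3\tau(\Pi))^{1/2}$, and similarly for $a'$. The eigenvalues of $e_d$ are holomorphic functions. So Lemma \ref{inversion} and the mean value property show that $e_d[a]$ and $e_d[a']$ tend to zero in probability, locally uniformly on $\mathbb S$. On any compact rectangle in $\mathbb S$ centred at $0$, we can thus write, with probability tending to one,
\[\frac{U_d(w)[a']}{U_d(w)[a]}=e^{i\theta^N_d(w)},\qquad\re\theta_d^N(0)\in(-\pi,\pi].\]
Here $\theta^N_d$ is holomorphic, and $\theta_d^N(w)-\overline{\theta_d^N(\bar w)}\to0$ in probability, locally uniformly.

For a paired carrier,
\[Z_V^N=\left|1+e_d(u+ib)[a']\right|^2\left(1-e^{-i\theta_d^N(u+ib)-i\theta_d^N(u-ib)}\right).\]
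By Lemma \ref{covariance}, $\E_N|\partial_uZ^N_V|^2$ is bounded in $N$, locally uniformly in $(u,b)$. It follows that the local $L^2$ norms of the harmonic function $\re(\theta_d^N)'$ are tight. Since also $\im(\theta_d^N)'(0)\to0$ and $\im\theta_d^N(0)\to0$, the functions $\theta_d^N$ are tight for locally uniform convergence. Let $(\theta_d)$ be a joint subsequential limit in law.

Part (b) follows from Lemma \ref{covariance}, because $|Z_V^N|\le2(\dim V)^2$. For (a), Proposition \ref{facts}(a) gives $H[a']-H[a]=-(\theta_2^N)'(0)/2$. The characteristic function of this variable is $\tau(O^*e^{itH}Oe^{-itH})$, which converges to the real number $\hat G(k,t)$.
\end{proof}

\subsection{Estimates on the real axis}

For simple carriers, the covariance is explicit. We will use the elementary identity
\begin{equation}\label{second}
-\frac{d^2}{dv^2}\tau\left(AX(v)AX(v)^{-1}\right)\Big|_{v=0}=\tau\left([X'(0),A]^2\right),
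\end{equation}
which holds whenever $X(0)=1$. The first derivative at $v=0$ vanishes.

\begin{lem}\label{real}
Let $d\ge2$ and $u\in\R$.\\
(a) It holds that $\|1-e^{-i\theta_d(u)}\|_2\lesssim kd(|u|+d)$.\\
(b) It holds that $\|\theta_d'(u)\|_2\lesssim k(|u|+d)\sqrt{\log d}$ and $\|\theta_d(u)\|_2\lesssim k(|u|+d)^2\sqrt{\log d}$.\\
(c) If $k\le d^{-2}$, then $\E\big(|\eps|\,|1-e^{-i\theta_d(d/2)}|\big)\gtrsim k^2d$.
\end{lem}
\begin{proof}
For $V=V_d(u)$, we have $(u^2+d^2/4)\cE(A)=(u^2+\frac14)A+\sum_aS^aAS^a$. Hence $\cE S^3=\lambda_d(u)S^3$, with $\lambda_d(u):=1-(u^2+d^2/4)^{-1}\in[0,1)$. Consequently,
\begin{equation}\label{explicit}
\frac{\Gamma(V_{d'}(u'),V_d(u))}{4|1-e^{ik}|^2}=\omega_{d'd}(u-u')\left(\frac1{1-\lambda_d(u)e^{ik}}+\frac1{1-\lambda_{d'}(u')e^{-ik}}-1\right),
\end{equation}
where $\omega_{d'd}:=\omega(S^3\otimes S^3)$.

When $d'=d$, we have $\omega_{dd}(v)=\tau(S_1^3\check K(v)S_1^3\check K(v)^{-1})$. So $\omega_{dd}(0)=(d^2-1)/12$, which gives (a). By \eqref{second}, \eqref{check} and \eqref{blocks}, $\omega_{dd}'(0)=0$ and $|\omega_{dd}''(0)|\lesssim\log d$. Fatou's lemma for difference quotients bounds $\E\theta_d'(u)^2$ by $\partial_u\partial_{u'}\Gamma$ at $u'=u$. The bracket in \eqref{explicit} has zero mixed derivative, so the first bound of (b) follows. The second is obtained by integration, using (a) and $|\theta_d(0)|\le\pi$ at the origin.

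When $d'=2$, \eqref{ratio} shows that $K$ is a multiple of $L_d(v)^{-1}$. As it commutes with $S^3+\sigma^3/2$,
\[\omega_{2d}(v)=\left(1-\lambda_d(v)\right)\|S^3\|_2^2=\frac{d^2-1}{12(v^2+d^2/4)}.\]
We differentiate \eqref{explicit} at $u'=0$, which (b) allows us to do under the expectation. Since $\lambda_2(0)=\lambda_2'(0)=0$,
\[2\,\E\left(|\eps|\,|1-e^{-i\theta_d(u)}|\right)\ge\frac{4|1-e^{ik}|^2\,|\omega_{2d}'(u)|}{|1-\lambda_d(u)e^{ik}|}.\]
At $u=d/2$, we have $|\omega_{2d}'(u)|\asymp d^{-1}$ and the denominator is at most $3d^{-2}$. This proves (c).
\end{proof}

\section{Relaxation of the carrier spin}\label{gapsec}

The purpose of this section is to show that a paired carrier forgets the direction of its spin at a rate that does not degenerate as $b\to\frac12$. The proof is a finite-dimensional computation, and only the statement is used later. The rate is expressed in terms of
\[\gamma_d(u):=\frac{d^2}{(u^2+d^2)^2}.\]

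\begin{lem}\label{gap}
There exists $c>0$ such that the following holds if $k(u^2+d^2)\le c$. On $(\cV,\|\cdot\|_2)$, the maps $\frac12(1+e^{\pm ik}\cE)$ have norm at most $1-c\gamma_d(u)$ for a paired carrier, and at most $1-cd^{-2}\gamma_d(u)$ for a split carrier.
\end{lem}
\begin{proof}
The partial trace is a contraction, so the parallelogram law gives
\[\left\|\tfrac12(1+e^{\pm ik}\cE)A\right\|_2^2\le\|A\|_2^2-\tfrac14\left(\|[R,A]\|_2-k\|A\|_2\right)_+^2.\]
Put $\cD:=\mathcal N\|[R,A]\|_2^2$, and note that $\mathcal N\asymp(u^2+d^2)^2$. It is enough to show that $\cD\gtrsim\|A\|_2^2$ for both types of carrier, and that $\cD\gtrsim d^2\|A\|_2^2$ for paired ones. Both sides are additive over the self-adjoint and skew-adjoint parts of $A$, so we assume $A=A^*\in\cV$. By \eqref{product}, with $W$ conjugated by $g$ where appropriate,
\[\cD=\tfrac14\left\|[J\cdot J,A]\right\|_2^2+\sum_a\left\|[W^a,A]\right\|_2^2+\tfrac12\|A\|_2^2.\]
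This gives the first inequality, and the second when $d<8$.

Now take a paired carrier with $d\ge8$, so that $W=uJ+M$. By the Wigner-Eckart theorem and \eqref{cg},
\begin{gather*}
\langle\ell,\mu|A|\ell,\mu\rangle=f_\ell\mu,\qquad\langle\ell,\mu|A|\ell-1,\mu\rangle=a_\ell\sqrt{\ell^2-\mu^2},\\
\langle\ell,\mu|M^3|\ell-1,\mu\rangle=m_\ell\sqrt{\ell^2-\mu^2},\qquad m_\ell^2=\frac{(\ell^2-4b^2)(d^2-\ell^2)}{4(4\ell^2-1)},
\end{gather*}
for some numbers $f_\ell$ and $a_\ell$, $1\le\ell<d$. Here $m_1\lesssim d$, and $m_\ell^2\asymp d(d-\ell)$ for $\ell\ge2$. Also, $\|A\|_2^2\asymp d^{-2}\sum_\ell\ell^3(f_\ell^2+|a_\ell|^2)$. Consider $[J\cdot J,A]$, and then the $(\ell+1,\ell-1)$ and $(\ell,\ell-1)$ blocks of $[W^3,A]=[M^3,A]$. Summing over $\mu$, these give
\begin{equation}\label{three}
\sum_{\ell=1}^{d-1}\ell^5|a_\ell|^2+\sum_{\ell=1}^{d-2}\ell^5|m_{\ell+1}a_\ell-m_\ell a_{\ell+1}|^2+\sum_{\ell=2}^{d-1}\ell^5m_\ell^2(f_\ell-f_{\ell-1})^2\lesssim d^2\cD.
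\end{equation}
For any sequence, the Cauchy-Schwarz inequality yields $|x_\ell-x_n|^2\lesssim\ell^{-1}\sum_{\ell\le j<n}j^2|x_{j+1}-x_j|^2$. Summing, we obtain the Hardy inequality
\begin{equation}\label{hardy}
\sum_{\ell_0\le\ell\le n}\ell^3|x_\ell-x_n|^2\lesssim\sum_{\ell_0\le\ell<n}\ell^5|x_{\ell+1}-x_\ell|^2,\qquad\ell_0\ge1.
\end{equation}

By the first sum in \eqref{three}, there is an $n\in[d/4,d/2]$ with $d^4|a_n|^2\lesssim\cD$, and moreover $\sum_{\ell\ge n}\ell^3|a_\ell|^2\lesssim\cD$. Applying \eqref{hardy} to $x_\ell=da_\ell/m_\ell$ with $\ell_0=2$, and using the second sum, extends this bound to $\sum_{\ell\ge2}\ell^3|a_\ell|^2$. The term $\ell=1$ of the second sum then gives $|a_1|^2\lesssim\cD$.

Similarly, \eqref{hardy} and the third sum give $\sum_{\ell\le n}\ell^3(f_\ell-f_n)^2\lesssim\cD$, while
\[\sum_{\ell>n}\ell^3(f_\ell-f_n)^2\le d^4\sum_{\ell>n}(d-\ell)(f_\ell-f_{\ell-1})^2\lesssim\cD.\]
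Altogether, $A_0:=A-f_nJ^3$ satisfies $\|A_0\|_2^2\lesssim d^{-2}\cD$.

It remains to bound $f_n$. Since $[W^1,J^3]=-iW^2$, pairing $[W^1,A]$ with $W^2$ shows that
\[|f_n|\,\|W^2\|_2^2\le\|W^2\|_2\,\cD^{1/2}+\left\|[W^1,W^2]\right\|_2\|A_0\|_2.\]
From the matrix elements, $\|J^a\|_2\asymp d$ and $\|M^a\|_2\asymp d^2$. These operators are orthogonal, so $\|W^2\|_2^2\asymp d^2(u^2+d^2)$. Next,
\[[W^1,W^2]=iu^2J^3+2iuM^3+[M^1,M^2].\]
The last term is a component of a vector operator and changes $\ell$ by an even amount, so it is block diagonal. It thus commutes with $g$ and equals $[M_0^1,M_0^2]$. This is a cubic polynomial in the spin matrices with bounded coefficients, and so has norm $O(d^3)$. Hence $\|[W^1,W^2]\|_2\lesssim d(u^2+d^2)$. We conclude that $|f_n|\lesssim d^{-2}\cD^{1/2}$, and therefore $\|A\|_2^2\lesssim d^{-2}\cD$.
\end{proof}

\section{Integrality on the effective scale}\label{intsec}

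We can now introduce the quantities that replace the soliton counts. Throughout this section and Subsection \ref{prelim}, we assume that
\begin{equation}\label{range}
D\ge3,\qquad D^{-6}\le k\le c_0D^{-2},
\end{equation}
where $c_0$ is small enough for Lemma \ref{gap} to apply whenever $d,|u|\le3D$. For $d\ge2$, let $q_d:=1-d^{-2}$ and
\begin{gather*}
\beta_d(u,b):=\theta_d(u+ib)+\theta_d(u-ib),\qquad\phi_d(u):=\theta_{d-1}(u)+\theta_{d+1}(u),\\
Y_d(u,b):=\beta_d(u,b)-q_d\phi_d(u).
\end{gather*}
These are real, and $\beta_d$ and $\phi_d$ are the phases of the paired and split carriers. In the language of the introduction, as $b\to\frac12$, they measure in units of $2\pi$ the changes in the number of empty slots and of all slots up to rapidity $u$. Thus $-Y_d=(\phi_d-\beta_d)-d^{-2}\phi_d$ corresponds to $\delta\psi-n\,\delta\phi$. The main result of the section gives first moment bounds of order $k^2$ for a local average of $Y_d$.

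\begin{prop}\label{key}
There is an absolute constant $p\ge4$ with the following property. Let
\[b_*:=\tfrac12-D^{-p},\qquad h:=D^{-4},\qquad\bar Y_d(u):=\frac1h\int_u^{u+h}Y_d(s,b_*)\,ds.\]
For $2\le d\le2D$ and $u,u'\in[-D-2,D+2]$ with $|u-u'|\le1$,
\[\E\left|e^{i\bar Y_d(u)}-1\right|+\E\left|\bar Y_d(u)-\bar Y_d(u')\right|\lesssim\kappa_d(u):=\frac{k^2(\log D)^6}{\gamma_d(u)}.\]
\end{prop}

\subsection{Growth towards the edge of the strip}

The first ingredient shows that $\beta_d$ grows only logarithmically as $b\to\frac12$.

\begin{lem}\label{complex}
Let $2\le d\le2D$, $|u|\le2D$ and $\eta:=\frac12-|b|>0$. Then
\[\left\|\theta_d'(u+ib)\right\|_2+\eta\left\|\theta_d''(u+ib)\right\|_2\lesssim\frac{k\log^2(D/\eta)}{\eta\sqrt{\gamma_d(u)}}.\]
\end{lem}
\begin{proof}
For now, allow $|u|\le3D$. Let $V'$ and $V$ be the paired carriers with parameters $(d,u',b)$ and $(d,u,b)$, and set $\alpha_x:=\partial_u\partial_{u'}\Gamma_x|_{u'=u}$. By Lemma \ref{covariance}, this is a positive semidefinite sequence, so $\alpha_{-x}=\bar\alpha_x$ and $|\alpha_x|\le\alpha_0$. By Fatou's lemma,
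\begin{equation}\label{fatou}
\E(\partial_u\beta_d)^2\le4|1-e^{ik}|^2\sum_{x\in\Z}e^{ikx}\alpha_x\le8k^2\Big|\sum_{x\ge0}e^{ikx}\alpha_x\Big|.
\end{equation}

We first estimate $\alpha_0$. Label the factors of $V'$ by $1,2$ and those of $V$ by $3,4$, and put $v:=u-u'$. Moving the flips in \eqref{four} to the right, we see that $K$ is
\[X(v):=\check K_{23}(v+2ib)\check K_{12}(v)\check K_{34}(v)\check K_{23}(v-2ib)\]
multiplied by the flip of $V'$ and $V$. As $X(0)=1$, \eqref{second} gives $\alpha_0=\tau([X'(0),S_1^3+S_2^3]^2)$. Write $P:=\check K_{23}(2ib)$ and $\Xi:=P^{-1}S_2^3P-S_2^3$. Then
\[P^{-1}X'(0)P=2\mathfrak h_{23}(2ib)+\mathfrak h_{12}(0)+\mathfrak h_{34}(0).\]
The last two terms commute with $S_1^3+S_2^3$. Hence $\alpha_0=\tau((A_1+A_2)^2)$, where
\[A_1:=2P^{-1}\left[\mathfrak h_{23}(2ib),S_2^3\right]P,\qquad A_2:=\left[\mathfrak h_{12}(0)+\mathfrak h_{34}(0),\Xi\right].\]
Both $A_1$ and $\Xi$ act only on the factors $2$ and $3$. By rotation invariance, the partial traces of $\mathfrak h_{12}(0)$ over factor $1$ and of $\mathfrak h_{34}(0)$ over factor $4$ are scalars. It follows that $\tau(A_1A_2)=0$.

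Since $\ell-2|b|\ge2\eta\ell$, the eigenvalues at \eqref{check} show that \eqref{blocks} applies with $a=\eta^{-1}$ to both $\Xi$ and $[\mathfrak h_{23}(2ib),S_2^3]$. Also $\|\mathfrak h(0)\|\lesssim\log d$. Therefore
\begin{equation}\label{alpha}
\alpha_0\le4\left\|[\mathfrak h_{23}(2ib),S_2^3]\right\|_2^2+\|A_2\|_2^2\lesssim\eta^{-2}(\log d)^3.
\end{equation}

We next carry out the sum over $x$. With $\mathcal P:=\frac12(1+e^{ik}\cE)$, we have $\sum_{x\ge0}e^{ikx}\cE^x=\frac12\sum_{n\ge0}\mathcal P^n$ on $\cV$, and so
\[\sum_{x\ge0}e^{ikx}\alpha_x=\frac12\sum_{n\ge0}\partial_u\partial_{u'}\,\omega\left(J^3\otimes\mathcal P^nJ^3\right)\Big|_{u'=u}.\]
Each term on the right is a convex combination of the numbers $e^{ikx}\alpha_x$, and hence has modulus at most $\alpha_0$.

There is also a second bound. By \eqref{check} and \eqref{gauge}, the norms of $g^{\pm1}$, of $X^{\pm1}$ and of the first two derivatives of $X^{\pm1}$ at $v=0$ are at most $(d/\eta)^C$. Moreover, $g$ does not depend on $u$, and $\|\partial_uR\|\lesssim1$. By Lemma \ref{gap}, the $n$th term thus has modulus at most $(d/\eta)^C(n+1)e^{-cn\gamma_d(u)}$.

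We use the first bound for $n\le C\gamma_d(u)^{-1}\log(D/\eta)$ and the second for larger $n$. Since $\gamma_d(u)\gtrsim D^{-4}$, \eqref{fatou} and \eqref{alpha} then give
\[\E(\partial_u\beta_d)^2\lesssim k^2\eta^{-2}\gamma_d(u)^{-1}\log^4(D/\eta).\]

As $\partial_u\beta_d=2\re\theta_d'(u+ib)$, this is the claimed bound for the real part of $\theta_d'$. By the Schwarz integral formula, $\eta|\theta_d''(u+ib)|$ is at most a constant times the average of $|\re\theta_d'|$ over the circle of radius $\eta/2$ about $u+ib$. This gives the bound on $\theta_d''$. Integrating it vertically from the real axis, where $\theta_d'$ is real, gives the bound on $\theta_d'$.
\end{proof}

\subsection{Splitting of the paired carrier}

At $b=\frac12$, the paired carrier breaks into a trivial part of dimension one and a split carrier of dimension $d^2-1$. The second ingredient shows that, after averaging in $u$, it acts as the corresponding mixture of the two.

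\begin{lem}\label{split}
Let $2\le d\le2D$ and $b=\frac12-\eta$ with $0<\eta\le\frac12$, and define
\[\zeta(u):=(1-q_d)+q_de^{-i\phi_d(u)}-e^{-i\beta_d(u,b)}.\]
For $u,u'\in[-2D,2D]$ with $0<|u-u'|\le1$,
\[\left|\E\left(\overline{\zeta(u')}\zeta(u)\right)\right|\le\eta\left(\frac D{|u-u'|}\right)^C.\]
\end{lem}
\begin{proof}
Write $V_b$ and $V_s$ for the paired and split carriers at $u$, and $V_b'$ and $V_s'$ for those at $u'$. Since $\zeta(u)=Z_{V_b}-q_dZ_{V_s}$, the expectation equals
\[\Psi(b):=\Gamma(V_b',V_b)-q_d\Gamma(V_b',V_s)-q_d\Gamma(V_s',V_b)+q_d^2\Gamma(V_s',V_s).\]
Summing the series at \eqref{gamma}, each $\Gamma$ is $4|1-e^{ik}|^2$ times
\begin{equation}\label{resolvent}
\omega\left(J^3\otimes(1-e^{ik}\cE)^{-1}J^3\right)+\omega\left((1-e^{-ik}\cE')^{-1}J^3\otimes J^3\right)-\omega\left(J^3\otimes J^3\right),
\end{equation}
with the inverses taken on $\cV$. Computing this without the conjugation by $g$, we see that $\Psi$ is a rational function of $b$.

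Put $\Lambda:=D/|u-u'|\ge3$ and $\delta:=\Lambda^{-C_1}$, for a large absolute constant $C_1$. We will show that $\Psi$ is holomorphic and bounded by $\Lambda^C$ on the complex disc $|b-\frac12|\le\delta$, and that $\Psi(\frac12)=0$. The Schwarz lemma then gives the result for $\eta\le\delta$. For $\eta>\delta$, it follows from $|\zeta|\le2$.

First consider $\omega$. For $b$ in the disc, the arguments of the factors of $K$ in \eqref{four} have real part at least $|u-u'|/2$ and imaginary part at most $2$, in modulus. The ratio at \eqref{ratio} and its inverse are thus at most $1+4/\max\{|u-u'|/2,\ell-2\}$ in modulus. Hence $K^{\pm1}$ are holomorphic on the disc, with norm at most $\Lambda^C$.

Next consider the inverses in \eqref{resolvent}. By Lemma \ref{gap}, they have norm $O(D^4)$ for the split carriers, and for the conjugated paired carriers at $b=\frac12-\delta$. The conjugated Lax matrix depends on $b$ only through $b^2$ and the numbers $\sqrt{\ell^2-4b^2}$. Taking the principal root for $\ell\ge2$ and either root for $\ell=1$, it varies by $O(D^C\delta^{1/2})$ over the disc. So, if $C_1$ is large, the conjugated inverses exist and have norm $O(D^4)$ on the whole disc.

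The determinant of $1-e^{\pm ik}\cE$ on $\cV$ is unchanged by the conjugation for $b\ne\frac12$, and by continuity the two determinants also agree at $b=\frac12$. The unconjugated inverses are therefore holomorphic on the disc. On its boundary, $\|g^{\pm1}\|\le\Lambda^C$. Thus $|\Psi|\le\Lambda^C$ there, and the maximum principle extends this to the interior.

Finally, let $b=\frac12$. By Proposition \ref{facts}(c), $V_b$ and $V_b'$ have proper non-zero submodules $V_0$ and $V_0'$. Consider the flag
\[V_0'\otimes V_0\subset V_0'\otimes V_b\subset V_0'\otimes V_b+V_b'\otimes V_0\subset V_b'\otimes V_b.\]
It consists of submodules for either order of the two Lax matrices. Up to scalar factors, its subquotients are the trivial module, $V_s$, $V_s'$ and $V_s'\otimes V_s$. Since $u\ne u'$, these are irreducible and pairwise non-isomorphic, by Proposition \ref{facts}(b). A submodule is then determined by its set of composition factors, so the isomorphism $K$ preserves the flag. By Schur's lemma, it induces on $V_s'\otimes V_s$ a multiple of the intertwiner of the split carriers.

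The operator $J^3$ preserves $V_0$. So does its image under any polynomial in $\cE$, and in particular $(1-e^{ik}\cE)^{-1}J^3$. These operators induce zero on the one-dimensional factor, and the corresponding operators of the split carrier on the other factor. The same holds for $V_b'$. In each trace in \eqref{resolvent}, only the block $V_s'\otimes V_s$ therefore contributes. Because the traces are normalized and $\dim V_s/\dim V_b=q_d$, we obtain
\[\Gamma(V_b',V_b)=q_d^2\Gamma(V_s',V_s).\]
The same argument, with a flag of length two, gives $\Gamma(V_b',V_s)=\Gamma(V_s',V_b)=q_d\Gamma(V_s',V_s)$. Hence $\Psi(\frac12)=0$.
\end{proof}

We close the section by combining the two ingredients.

\begin{proof}[Proof of Proposition \ref{key}]
A bar will denote the average over $[u,u+h]$, and $\mathrm{Var}$ the variance with respect to this average. We take $b=b_*$. Applying Lemma \ref{split} to pairs of points more than $hD^{-24}$ apart, and $|\zeta|\le2$ to the remaining pairs, we find
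\[\E\Big|\frac1h\int_u^{u+h}\zeta(s)\,ds\Big|^2\lesssim D^{-24}+D^{-p}D^{29C}\lesssim k^4,\]
provided that $p$ is large enough. This fixes $p$.

Integrating Lemma \ref{complex} vertically gives
\begin{equation}\label{vertical}
\E\left(\beta_d(u,b_*)-2\theta_d(u)\right)^2\lesssim\kappa_d(u),\qquad|u|\le2D.
\end{equation}
Note that $\gamma_d(u)^{-1}\ge u^2+d^2$, and that $\kappa_d$ changes by a bounded factor over bounded distances. By \eqref{vertical} and Lemma \ref{real}(b), the increments of $\beta_d(\cdot,b_*)$, $\phi_d$ and $\bar Y_d$ over distances at most one thus have second moment $O(\kappa_d(u))$. Lemma \ref{real}(b) also gives $d^{-2}\E\bar\phi_d^{\,2}\lesssim\kappa_d(u)$.

By Taylor's theorem, the mean of $e^{iX}$ differs from the value of $e^{iX}$ at the mean of $X$ by at most half the variance of $X$. We apply this three times: to $\beta_d$, to $\phi_d$, and to a variable that equals $\bar\phi_d$ with probability $q_d$ and zero otherwise. The result is
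\[\left|e^{i\bar\beta_d}-e^{iq_d\bar\phi_d}\right|\le\Big|\frac1h\int_u^{u+h}\zeta(s)\,ds\Big|+\mathrm{Var}\,\beta_d+\mathrm{Var}\,\phi_d+d^{-2}\bar\phi_d^{\,2}.\]
Taking expectations yields $\E|e^{i\bar Y_d(u)}-1|\lesssim\kappa_d(u)$. The other bound follows by applying $|x|\lesssim|e^{ix}-1|+x^2$ to $x=\bar Y_d(u)-\bar Y_d(u')$.
\end{proof}

\section{Transport bounds}\label{transec}

It remains to relate the effective counts to the energy transfer $\eps$. We do this in Subsection \ref{prelim}, and prove the main results in Subsection \ref{derive}.

\subsection{Decomposition of the energy}\label{prelim}

Fix a smooth $\chi:\R_+\to[0,1]$ that equals one on $[0,1]$ and zero on $[2,\infty)$. For $d\ge2$, set
\[\chi_d(u):=\chi\left(\frac{u^2+d^2}{dD}\right),\qquad\rho_d:=d(p_{d-1}-p_{d+1}),\qquad p_j(u):=\frac1{u^2+j^2/4}.\]
Then $\rho_d=d^2p_{d-1}p_{d+1}\asymp\gamma_d$. The function $\chi_d$ vanishes unless $d\le2D$ and $|u|\le D$, and $\gamma_d\gtrsim D^{-2}$ on its support. Its derivatives in $u$ and $d$ are supported where
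\begin{equation}\label{shell}
u^2+d^2\asymp dD,\qquad\mbox{and hence}\qquad\gamma_d(u)\asymp D^{-2}.
\end{equation}
For $j=1,2$, they satisfy $|\partial_u^j\chi_d|\lesssim(dD)^{-j/2}$ and $|\partial_d^j\chi_d|\lesssim d^{-j}$.

\begin{lem}\label{energy}
It holds that
\[\Big\|8\pi\eps+\sum_{d\ge2}\int\chi_d\rho_d\bar Y_d'\,du\Big\|_2\lesssim\frac{k(\log D)^3}D.\]
\end{lem}
\begin{proof}
Call a random variable negligible if its $L^2$ norm satisfies this bound. By \eqref{vertical} and Lemma \ref{real}(b), $\|Y_d(u,b_*)\|_2\lesssim kD^2(\log D)^3$ in the relevant range. Moreover $\int|(\chi_d\rho_d)''|\lesssim1$, there are at most $2D$ terms, and $h=D^{-4}$. Integrating by parts, we may thus replace $\bar Y_d$ by $Y_d(\cdot,b_*)$ with a negligible error.

We next move the terms involving $\beta_d$ to the real axis. For $0\le b\le b_*$, let
\[F_d(u,b):=\int_0^{b_*-b}\re\rho_d(u+iy)\,dy.\]
This is harmonic and vanishes at $b=b_*$. The function $\partial_u\beta_d$ is harmonic and even in $b$. Green's identity therefore gives
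\[\int\chi_d\rho_d\,\partial_u\beta_d(u,b_*)\,du=\int2\chi_d\re\rho_d(u+ib_*)\,\theta_d'\,du-\int_0^{b_*}\!\!\int\partial_u\beta_d\,\Delta(\chi_dF_d)\,du\,db.\]
Here $\Delta(\chi_dF_d)=\chi_d''F_d+2\chi_d'\partial_uF_d$ is supported in the region \eqref{shell}, at a distance at least $\frac12$ from the poles of $\rho_d$. It is thus $O((\frac12-b)(dD)^{-1}D^{-2})$. By Lemma \ref{complex}, the double integrals have total norm at most a constant times
\[\sum_{d\le2D}(dD)^{1/2}\cdot(dD)^{-1}D^{-2}\cdot kD(\log D)^2,\]
so they are negligible.

By partial fractions, $2j\re p_j(u+ib)=(j-2b)p_{j-2b}(u)+(j+2b)p_{j+2b}(u)$. Writing $\eta:=D^{-p}$, and interpreting $q_1\rho_1$ as zero, we deduce that
\begin{equation}\label{tba}
2\re\rho_d(u+ib_*)=q_{d-1}\rho_{d-1}(u)+q_{d+1}\rho_{d+1}(u)+\mathbf 1_{\{d=2\}}\frac{4\eta}{u^2+\eta^2}+O(\eta).
\end{equation}
Since $\eta\le D^{-4}$, Lemma \ref{real}(b) shows that the last term makes a negligible contribution. By Lemmas \ref{real}(b) and \ref{complex}, $\|\theta_2'(u)-\theta_2'(0)\|_2\lesssim k|u|(\log D)^2$. The third term in \eqref{tba} therefore contributes $4\pi\theta_2'(0)=-8\pi\eps$, up to a negligible error.

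Combining the first two terms in \eqref{tba} with those coming from $-q_d\phi_d$, we are left with $\sum_{d\ge2}\int s_d\theta_d'\,du$, where
\[s_d:=(\chi_d-\chi_{d-1})q_{d-1}\rho_{d-1}+(\chi_d-\chi_{d+1})q_{d+1}\rho_{d+1},\]
and the first summand is absent for $d=2$. The function $s_d$ is supported in the region \eqref{shell}. Since $|\partial_d(q_d\rho_d)|\lesssim\gamma_d/d$, Taylor expansion in $d$ gives $|s_d|\lesssim d^{-2}D^{-2}$. By Lemma \ref{real}(b), the remaining sum has norm at most a constant times
\[\sum_{d\le2D+1}(dD)^{1/2}\cdot d^{-2}D^{-2}\cdot k(dD\log D)^{1/2},\]
and so it too is negligible.
\end{proof}

Proposition \ref{key} controls the values of $\bar Y_d$ only modulo $2\pi$. The next lemma deals with this by rounding the coefficients to integers.

\begin{lem}\label{round}
Let $t:=D^3$ and $X_d:=\frac t{8\pi}\int\chi_d\rho_d\bar Y_d'\,du$. Then
\[\sum_{d\ge2}\E\left|e^{iX_d}-1\right|\lesssim k^2D^4(\log D)^6.\]
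\end{lem}
\begin{proof}
Fix $d$, and put $f:=t\chi_d\rho_d/8\pi$. For $j\in\Z$, write $f(j)=n_j+\nu_j$ with $n_j\in\Z$ and $\nu_j\in[0,1)$. Integration and summation by parts give
\begin{align*}
X_d={}&-\sum_j(n_{j+1}-n_j)\bar Y_d(j)+\sum_j\nu_j\left(\bar Y_d(j)-\bar Y_d(j-1)\right)\\
&-\sum_j\int_j^{j+1}f'(u)\left(\bar Y_d(u)-\bar Y_d(j)\right)du.
\end{align*}
The function $x\mapsto|e^{ix}-1|$ is even, subadditive and at most $|x|$. Proposition \ref{key} thus yields
\[\E\left|e^{iX_d}-1\right|\lesssim\sum_j\kappa_d(j)\left(1+\int_j^{j+1}|f'(u)|\,du\right),\]
where the sum is over the $O(D)$ integers within distance one of the support of $\chi_d$. For these, $\kappa_d(j)\lesssim k^2D^2(\log D)^6$. Also $|f'(u)|\lesssim t\gamma_d(u)/(|u|+d)$. Hence
\[\E\left|e^{iX_d}-1\right|\lesssim k^2(\log D)^6\left(D^3+t\log(4D/d)\right),\]
and summing over $d\le2D$ completes the proof.
\end{proof}

\subsection{Derivation of the main results}\label{derive}

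As $\hat G(\cdot,t)$ is even and continuous, it is enough in the next two proofs to consider $k\in(0,\pi]\cap2\pi\mathbb Q$.

\begin{proof}[Proof of Theorem \ref{upper}]
By Proposition \ref{phases}(a) and Lemma \ref{real}(b),
\begin{equation}\label{trivial}
0\le1-\hat G(k,t)\le\min\left\{2,t^2\E\eps^2\right\}\lesssim\min\left\{1,k^2t^2\right\}.
\end{equation}
This covers $t\le27$. Otherwise, set $D:=t^{1/3}$, and note that \eqref{trivial} also covers $k>c_0D^{-2}$.

Suppose that \eqref{range} holds, and let $X:=\sum_dX_d$. For real $x$ and $y$, we have $1-\cos(x-y)\le x^2+2|e^{iy}-1|$. By Lemmas \ref{energy} and \ref{round},
\[1-\hat G(k,t)\le\E(t\eps+X)^2+2\sum_d\E\left|e^{iX_d}-1\right|\lesssim k^2\left(t^2D^{-2}+D^4\right)(\log D)^6,\]
which is the required bound.

There remains the case $k<D^{-6}=t^{-2}$. For $0<k\le t^{-2}$, Taylor expansion and \eqref{lr} give
\[\frac{1-\hat G(k,t)}{k^2}=\frac12\sum_xx^2G(x,t)+O(k^2t^5),\]
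and the error is $O(t)$. The bound already established at $k=t^{-2}$ therefore extends to all smaller $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
The truncation inequality for characteristic functions, together with Theorem \ref{upper} and \eqref{trivial}, gives for $t^{-1}\le y\le1$ that
\[\mathbf P(|\eps|>y)\le y\int_0^{2/y}\left(1-\hat G(k,s)\right)ds\lesssim k^2y^{-4/3}(\log t)^6.\]
Integrating, and using $\E\eps^2\lesssim k^2$ for $|\eps|>1$, we obtain
\[\E\left(|\eps|\mathbf 1_{\{|\eps|>1/t\}}\right)\lesssim k^2t^{1/3}(\log t)^6.\]
Let $d:=\lceil C_2t^{1/3}(\log t)^6\rceil$ and $Z:=1-e^{-i\theta_d(d/2)}$, and suppose that $k\le d^{-2}$. As $|Z|\le2$, we can fix $C_2$ so large that the event $\{|\eps|>1/t\}$ accounts for at most half of the lower bound in Lemma \ref{real}(c). By the Cauchy-Schwarz inequality and Lemma \ref{real}(a),
\[k^2d\lesssim\E\left(|\eps||Z|\mathbf 1_{\{|\eps|\le1/t\}}\right)\lesssim kd^2\,\E\left(\eps^2\mathbf 1_{\{|\eps|\le1/t\}}\right)^{1/2}.\]
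We conclude that
\[1-\hat G(k,t)\gtrsim t^2\,\E\left(\eps^2\mathbf 1_{\{|\eps|\le1/t\}}\right)\gtrsim\frac{k^2t^2}{d^2}\gtrsim k^2t^{4/3}(\log t)^{-12}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Divide the bounds of Theorems \ref{upper} and \ref{lower} by $k^2$, and let $k\to0$, using \eqref{lr}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{transfer}]
By Fej\'er's identity,
\[\sum_x|x|G(x,t)=\frac1{2\pi}\int_{-\pi}^\pi\frac{1-\hat G(k,t)}{1-\cos k}\,dk.\]
By Theorem \ref{upper} and \eqref{trivial}, the integrand is non-negative and at most $C\min\{t^{4/3}(\log t)^6,k^{-2}\}$, which gives the upper bound. For the lower bound, restrict the integral to the range of $k$ in Theorem \ref{lower}.
\end{proof}

\end{document}
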